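\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[american]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{braket}
\usepackage[margin=2.6cm,bmargin=3cm,tmargin=3cm]{geometry}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
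\numberwithin{equation}{section}

\begin{document}

\title{Exact noise thresholds of quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quantum channel has zero quantum capacity if and only if all of its tensor powers satisfy a symmetrized Kadison--Schwarz inequality. Combined with the intertwining technique for gradient estimates, this determines the exact noise threshold for independent bit and phase flips, the dephrasure channel, generalized amplitude damping and the bosonic thermal noise channels. As an application we prove that the BB84 protocol with one-way post-processing tolerates every error rate below the no-cloning bound $(2-\sqrt2)/4\approx 14.64\%$.
\end{abstract}

\maketitle

\section{Introduction}

How much noise a channel can carry before its quantum capacity vanishes is one of the oldest questions of quantum information theory. The capacity is a limit of optimization problems over arbitrarily many channel uses \cite{Dev05}, and the limit cannot be dropped \cite{DSS98}. For most standard noise models, the threshold has therefore only been located between the performance of the best code at hand and the no-cloning bound, at which the environment can reproduce the output.

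These gaps are wide. For independent bit and phase flips with probability $q$, the no-cloning bound is $q=14.64\%$ \cite{FGG+97,SS08}, while the codes known to us stop below $12\%$ \cite{FW08,BL25,A+26}. For the BB84 protocol with one-way post-processing the bound is the same \cite{FGG+97,MCL06}, and the tolerable error rate has been raised from $11.0\%$ \cite{SP00} to $12.4\%$ \cite{KGR05} and $12.9\%$ \cite{SRS08,KR08}. For additive Gaussian noise of variance $\nu$, thermal inputs work for $\nu<1/e$ \cite{HW01} and the no-cloning bound is $\nu=1/2$ \cite{LKAW19}; see \cite{M+26} for a recent gain over thermal inputs. In this article we close these three gaps. In each case the no-cloning bound is the true threshold.

Our approach comes from the work of Wirth and Zhang \cite{WZ21} on complete gradient estimates. They compare quadratic forms built from operator means of left and right multiplication, and they reduce such comparisons to tensor stable conditions of Kadison--Schwarz type for an intertwining map that need not be completely positive. For a channel with Heisenberg picture $\Phi$, the relevant comparison turns out to be
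\begin{equation}\label{eq:S}
\Phi(z)^\ast\Phi(z)\leq \tfrac12\,\Phi(z^\ast z+zz^\ast).\tag{S}
\end{equation}
It has the shape of a gradient estimate with the right trivial mean on one side and the arithmetic mean on the other. Our main result, Theorem \ref{thm:main}, says that \emph{the quantum capacity is zero if and only if every tensor power of the channel satisfies \eqref{eq:S}}. Thus a single operator $z$ can certify positive capacity, and a single intertwiner can certify zero capacity.

The article is organized as follows. In Section \ref{sec:basics} we fix notation, state the main result, prove its easy half and record an entropy estimate.

In Section \ref{sec:intertwining} we carry the intertwining theorem of \cite{WZ21} over from semigroups to pairs of channels, where it yields an inequality between capacities.

In Section \ref{sec:hardy} we prove the other half of the main result. A violation of \eqref{eq:S} allows the receiver to estimate either of two conjugate collective variables more precisely than a joint measurement could. We turn this into a code by means of a one-sided form of Hardy's uncertainty principle. As examples we obtain the thresholds of the generalized amplitude damping channel and of all phase-insensitive Gaussian channels on one mode. For the depolarizing channel we prove positive capacity up to error probability $0.2213$. The previous values known to us, $0.1913$ \cite{FW08} and about $0.194$ \cite{A+26}, are much smaller, but we do not determine this threshold.

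In Section \ref{sec:flips} the two methods meet. We find the threshold for every flagged mixture of independent bit and phase flips. This includes the dephrasure channel, whose capacity vanishes strictly before the no-cloning bound known for it. Finally we settle the one-way threshold of BB84 and raise the tolerable error rate of the six-state protocol from $14.59\%$ \cite{KR08} to $16.24\%$, against the upper bound $1/6$.

\subsection*{Note on the literature} The earlier bounds quoted above are the best that we know of. The recent preprints \cite{A+26,M+26,ZW26} are cited from memory, and no proof depends on them.

\section{Quantum capacity and the symmetrized Schwarz inequality}\label{sec:basics}

Channels act on finite-dimensional systems unless stated otherwise. A classical register in the output is modeled by a direct sum of matrix algebras. Logarithms are natural, $t_+=\max\{t,0\}$, and $X,Y,Z$ are the Pauli matrices. We refer to \cite{Wil17} for the following facts.

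Let $\cN$ be a channel with Stinespring isometry $V\colon \cH_A\to\cH_B\otimes\cH_E$, adjoint $\cN^\dagger(z)=V^\ast(z\otimes1)V$ and complementary channel $\cN^c$. Its quantum capacity is
\begin{equation*}
Q(\cN)=\sup_{n,\rho}\frac1n I_c(\rho,\cN^{\otimes n}),\qquad I_c(\rho,\cN)=H(\cN\rho)-H(\cN^c\rho).
\end{equation*}
Composing with other channels on either side does not increase $Q$. If $Q(\cN)>0$, then the identity channel on a qubit is a limit of channels $\mathcal D_n\circ\cN^{\otimes n}\circ\mathcal E_n$. The channel $\cN$ is \emph{antidegradable} if $\cN=\mathcal D\circ\cN^c$ for some channel $\mathcal D$. In this case $Q(\cN)=0$, which is the no-cloning bound.

For a state $\omega$ let $L(\omega)$ and $R(\omega)$ denote left and right multiplication by $\omega$ on the Hilbert--Schmidt space. For an operator mean $\Lambda$ \cite{KA80} put
\begin{equation*}
\norm{x}_{\Lambda,\omega}^2=\langle x,\Lambda(L(\omega),R(\omega))x\rangle.
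\end{equation*}
The right trivial mean gives $\tr(\omega x^\ast x)$ and the arithmetic mean gives $\frac12\tr(\omega(x^\ast x+xx^\ast))$.

\begin{definition}
A channel $\cN$ satisfies the \emph{symmetrized Schwarz inequality} if \eqref{eq:S} holds for $\Phi=\cN^\dagger$ and all $z$. Equivalently, $\norm{\cN^\dagger z}_{\mathrm{right},\omega}\leq\norm{z}_{\mathrm{ari},\cN\omega}$ for all $z$ and all states $\omega$.
\end{definition}

\begin{theorem}\label{thm:main}
A channel $\cN$ has $Q(\cN)=0$ if and only if $\cN^{\otimes n}$ satisfies \eqref{eq:S} for every $n\geq1$.
\end{theorem}

\begin{proof}[Proof of the ``if'' part]
Suppose that $\Phi$ satisfies \eqref{eq:S}, let $\Phi_1,\Phi_2$ be unital and completely positive, and put $w=\Phi_2(z)$. The Kadison--Schwarz inequality for $\Phi_1$ and $\Phi_2$ gives
\begin{equation*}
\abs{\Phi_1\Phi(w)}^2\leq\Phi_1(\abs{\Phi(w)}^2)\leq\tfrac12\Phi_1\Phi(w^\ast w+ww^\ast)\leq\tfrac12\Phi_1\Phi\Phi_2(z^\ast z+zz^\ast).
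\end{equation*}
Hence all channels $\mathcal D_n\circ\cN^{\otimes n}\circ\mathcal E_n$ satisfy \eqref{eq:S}, and so do their limits. The identity on a qubit violates \eqref{eq:S} for $z=\ket1\bra0$.
\end{proof}

The converse is proved in Section \ref{sec:hardy}. It relies on the following form of the complementarity between amplitude and phase information (compare \cite{Koa09}). We allow for an additional system $A'$ that belongs neither to the receiver nor to the environment. It is only needed for key distribution.

\begin{lemma}\label{lem:entropy}
Let $V\colon\cH\to\cH_B\otimes\cH_{A'}\otimes\cH_E$ be an isometry, $\xi_\pm\in\cH$ non-zero vectors and $m=\norm{\xi_+}^2+\norm{\xi_-}^2$. Let $U$ take the values $\pm$ with probabilities $\norm{\xi_\pm}^2/m$, and prepare the state $V\xi_U/\norm{\xi_U}$. Let $O$ be the outcome of measuring a self-adjoint operator $G$ on $\cH_B$. For an operator $0\leq F\leq1$ on $\cH_B\otimes\cH_{A'}$ write $\norm{\xi}_F=\norm{F^{1/2}V\xi}$. Then
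\begin{align}
m\,H(U|O)&\leq\sum_\pm\langle V\xi_\pm,\log(1+e^{\mp G})V\xi_\pm\rangle,\label{eq:bob}\\
m\,H(U|E)&\geq\tfrac14\big(\norm{\xi_++\xi_-}_F-\norm{\xi_+-\xi_-}_F\big)^2.\label{eq:eve}
\end{align}
If $A'$ is trivial and $\cN$ is the channel defined by $V$, then $\rho=\frac1m\sum_\pm\ket{\xi_\pm}\bra{\xi_\pm}$ satisfies $I_c(\rho,\cN)\geq H(U|E)-H(U|O)$.
\end{lemma}

\begin{proof}
The conditional entropy is at most the cross entropy with respect to any conditional distribution. The choice $(1+e^{\mp O})^{-1}$ gives \eqref{eq:bob}.

Let $P_{\mathrm{err}}$ be the least error probability for guessing $U$ from $E$. The conditional entropy dominates the min-entropy \cite{Tom16}, so $H(U|E)\geq-\log(1-P_{\mathrm{err}})\geq P_{\mathrm{err}}$. Let $0\leq M\leq 1$ be an optimal test on $\cH_E$ and put $\eta_\pm=F^{1/2}V\xi_\pm$. Since $M$ and $F$ act on different factors,
\begin{equation*}
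mP_{\mathrm{err}}=\norm{M^{1/2}V\xi_+}^2+\norm{(1-M)^{1/2}V\xi_-}^2\geq\norm{M^{1/2}\eta_+\oplus(1-M)^{1/2}\eta_-}^2.
\end{equation*}
With $s=\frac12(\eta_++\eta_-)$ and $d=\frac12(\eta_+-\eta_-)$, the last vector is the sum of $M^{1/2}s\oplus(1-M)^{1/2}s$ and $M^{1/2}d\oplus(-(1-M)^{1/2}d)$. These have norms $\norm s$ and $\norm d$, and \eqref{eq:eve} follows from the triangle inequality.

If $A'$ is trivial, the state of $BE$ given $U$ is pure, so $H(B|U)=H(E|U)$. Thus $I_c(\rho,\cN)=I(U;B)-I(U;E)=H(U|E)-H(U|B)$, and $H(U|B)\leq H(U|O)$.
\end{proof}

\section{Capacity bounds through intertwining}\label{sec:intertwining}

The next result is the analog of \cite[Theorem 3.1]{WZ21} for two channels with the same input, and its central step is taken from there.

\begin{theorem}\label{thm:intertwining}
Let $\cN$ and $\cM$ be channels with the same input. Suppose that $J$ is a linear $\ast$-preserving map from the output algebra of $\cN$ to that of $\cM$ such that
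\begin{enumerate}[(i)]
\item $\cM^\dagger J=\cN^\dagger$,
\item $\big[\cM^\dagger(J(x_i)^\ast J(x_j))\big]_{i,j}\leq\big[\cN^\dagger(x_i^\ast x_j)\big]_{i,j}$ for a basis $(x_i)$ of the output algebra of $\cN$.
\end{enumerate}
Then $Q(\cN)\leq Q(\cM)$.
\end{theorem}

\begin{proof}
We first compare relative entropies. For every input state $\omega$, condition (ii) gives
\begin{equation*}
J^\dagger R(\cM\omega)J\leq R(\cN\omega),\qquad J^\dagger L(\cM\omega)J\leq L(\cN\omega),
\end{equation*}
where the second inequality follows from the first by passing to adjoints of the arguments. By the transformer inequality \cite[Theorem 3.5]{KA80} and monotonicity, every operator mean satisfies
\begin{equation}\label{eq:means}
\norm{Jx}_{\Lambda,\cM\omega}\leq\norm{x}_{\Lambda,\cN\omega}.
\end{equation}
Let $\Lambda$ be the logarithmic mean and put $\gamma_\omega(T)=\sup_x\big(2\operatorname{Re}\tr(x^\ast T)-\norm x_{\Lambda,\omega}^2\big)$. This is the Hessian of $\omega\mapsto\tr(\omega\log\omega)$, so Taylor's formula gives
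\begin{equation*}
D(\rho\Vert\sigma)=\int_0^1(1-t)\,\gamma_{\sigma+t(\rho-\sigma)}(\rho-\sigma)\,dt
\end{equation*}
for states with $\operatorname{supp}\rho\subset\operatorname{supp}\sigma$. By (i) we have $\tr(x^\ast\cN T)=\tr((Jx)^\ast\cM T)$. Together with \eqref{eq:means} this shows $\gamma_{\cN\omega}(\cN T)\leq\gamma_{\cM\omega}(\cM T)$, and therefore
\begin{equation}\label{eq:relent}
D(\cN\rho\Vert\cN\sigma)\leq D(\cM\rho\Vert\cM\sigma).
\end{equation}

Both block matrices in (ii) are positive, and for product bases they are multiplicative under tensor products. Thus $\id\otimes J^{\otimes n}$ satisfies (i) and (ii) for $\id\otimes\cN^{\otimes n}$ and $\id\otimes\cM^{\otimes n}$, and \eqref{eq:relent} holds for these channels as well. If $\psi$ purifies $\rho$ with a reference system of dimension $d$, then
\begin{equation*}
I_c(\rho,\cN^{\otimes n})=D\big((\id\otimes\cN^{\otimes n})\psi\,\big\Vert\,(\id\otimes\cN^{\otimes n})(\tfrac1d\otimes\rho)\big)-\log d.
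\end{equation*}
Hence $I_c(\rho,\cN^{\otimes n})\leq I_c(\rho,\cM^{\otimes n})$.
\end{proof}

\begin{remark}
If $J$ is unital and completely positive, this is the data processing inequality. The gain comes from maps $J$ that are not positive. The relation \eqref{eq:relent} is a less noisy order, as studied in \cite{Wat12,HRF22}; see also \cite{Hir26}. Zhu and Wang \cite{ZW26} used a lift of observables of this kind to construct a qutrit channel of zero capacity that is neither antidegradable nor PPT.
\end{remark}

\section{Positive capacity through the uncertainty principle}\label{sec:hardy}

Let $\hat x$ and $\hat p=-i\,d/dx$ be position and momentum on $L^2(\IR)$. We regard $L^2(\IR_+)$ as a subspace of $L^2(\IR)$. The first lemma is dual to Hardy's uncertainty principle \cite{Har33}, with decay required on a half-line only. Its proof adapts the classical Phragm\'en--Lindel\"of argument.

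\begin{lemma}\label{lem:hardy}
Let $\alpha,\beta>0$ with $\alpha\beta>1/4$. For every $v\in L^2(\IR)$ and $\epsilon>0$ there exists $\xi\in L^2(\IR_+)$ with
\begin{equation*}
\norm{e^{-\alpha\hat x^2}\xi}<\epsilon,\qquad\norm{e^{-\beta\hat p^2}\xi-v}<\epsilon.
\end{equation*}
\end{lemma}

\begin{proof}
We show that $\xi\mapsto(e^{-\alpha\hat x^2}\xi,e^{-\beta\hat p^2}\xi)$ has dense range in $L^2(\IR_+)\oplus L^2(\IR)$. If $(w,u)$ is orthogonal to the range, then $e^{-\beta\hat p^2}u=-e^{-\alpha\hat x^2}w$ a.e.\ on $\IR_+$. It suffices to prove $u=0$. Put
\begin{equation*}
f(x)=\int_x^{x+1}(e^{-\beta\hat p^2}u)(y)\,dy.
\end{equation*}
Then $\abs{f(x)}\leq\norm we^{-\alpha x^2}$ for $x\geq0$. The Fourier transform of $f$ is $e^{-\beta p^2}$ times the integrable function $\hat u(p)(e^{ip}-1)/(ip)$. Hence $f$ extends to an entire function with $\abs{f(x+iy)}\leq Ce^{y^2/4\beta}$, and $f=0$ only if $u=0$. After enlarging $C$, the entire function $h(\zeta)=e^{\zeta^2/4\beta}f(\zeta)$ satisfies
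\begin{equation*}
\abs{h(x+iy)}\leq Ce^{x^2/4\beta}\quad(x,y\in\IR),\qquad\abs{h(x)}\leq Ce^{-\delta x^2}\quad(x\geq0),
\end{equation*}
where $\delta=\alpha-1/(4\beta)>0$.

Fix $\theta\in(0,\pi/2)$ and let $\kappa=\cot\theta/(8\beta)$. The function $h(\zeta)e^{i\kappa\zeta^2}$ is bounded by $C$ on the rays $\arg\zeta=0$ and $\arg\zeta=\theta$, and it has order at most $2<\pi/\theta$. By the Phragm\'en--Lindel\"of principle it is bounded by $C$ between these rays. Letting $\theta\to\pi/2$ gives $\abs h\leq C$ in the first quadrant. The fourth quadrant is treated in the same way.

Now let $t>0$. The function $h(\zeta)e^{t\zeta}$ has exponential type in the right half-plane and is bounded on $\IR_+$ and on $i\IR$. It is therefore bounded in both quadrants, and hence bounded in the half-plane by its supremum on $i\IR$. Thus $\abs{h(\zeta)}\leq Ce^{-t\operatorname{Re}\zeta}$ for $\operatorname{Re}\zeta\geq0$. Letting $t\to\infty$ gives $h=0$.
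\end{proof}

We next solve a model problem, in which the receiver can measure either position or momentum with Gaussian noise. For $\sigma\geq0$ write $f_\sigma(x)=\IE f(x+\sigma W)$, where $W$ is a standard normal variable.

\begin{lemma}\label{lem:model}
Let $\sigma,\tau\geq0$ with $\sigma\tau<1/2$. There exist $\xi_\pm\in L^2(\IR)$ and bounded continuous functions $g\colon\IR\to\IR$ and $h\colon\IR\to[0,1]$ such that
\begin{equation}\label{eq:model}
\sum_\pm\langle\xi_\pm,\ell^\pm_\sigma(\hat x)\xi_\pm\rangle<\tfrac14\big(\norm{\xi_++\xi_-}_h-\norm{\xi_+-\xi_-}_h\big)^2,
\end{equation}
where $\ell^\pm=\log(1+e^{\mp g})$ and $\norm\xi_h^2=\langle\xi,h_\tau(\hat p)\xi\rangle$.
\end{lemma}

\begin{proof}
Choose $\sigma_1>\sigma$ and $\tau_1>\tau$ with $\sigma_1\tau_1<1/2$. Put $\alpha=1/(4\sigma_1^2)$ and $\beta=1/(4\tau_1^2)$, so that $\alpha\beta>1/4$. For $h(y)=\exp(-y^2/(2\tau_1^2-2\tau^2))$ we have $\norm\xi_h=c\norm{e^{-\beta\hat p^2}\xi}$ with a constant $c>0$.

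Let $\ell(y)=\log(1+e^{-y^3})$. We claim that
\begin{equation}\label{eq:loss}
\ell_\sigma(x)\leq Ce^{-2\alpha x^2}\qquad\text{for }x\geq0.
\end{equation}
On $y\geq0$ we have $\ell(y)\leq e^{-y^3}\leq C_1\exp(-y^2/(2\sigma_1^2-2\sigma^2))$, so this part of the Gaussian average is at most $C_1e^{-x^2/2\sigma_1^2}$. On $y<0$ we have $\ell(y)\leq1+\abs y^3$ and $(x-y)^2\geq x^2+y^2$. This part is thus at most $C_2e^{-x^2/2\sigma^2}$, and it is absent if $\sigma=0$. This proves \eqref{eq:loss}.

Fix an even unit vector $v\in L^2(\IR)$ and $\epsilon\in(0,1/2)$ with $2C\epsilon^2<c^2(1-2\epsilon)^2$. Take $\xi$ from Lemma \ref{lem:hardy} and put $\xi_\pm(x)=\xi(\pm x)$. Both vectors $e^{-\beta\hat p^2}\xi_\pm$ lie within $\epsilon$ of $v$, so the right side of \eqref{eq:model} is at least $c^2(1-2\epsilon)^2$.

Finally let $g(y)$ be $y^3$ truncated to the interval $[-K,K]$. Then $\ell^\pm(y)\leq\ell(\pm y)+e^{-K}$. By \eqref{eq:loss}, the left side of \eqref{eq:model} is at most $2C\epsilon^2+2e^{-K}\norm\xi^2$, and it remains to take $K$ large.
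\end{proof}

The model is transferred to many uses of a finite-dimensional channel by a quantum central limit argument in the spirit of \cite{CH71}.

\begin{proposition}\label{prop:clt}
Let $V\colon\cH\to\cH_B\otimes\cH_{A'}\otimes\cH_E$ be an isometry and let $\psi,\phi\in\cH$ be orthonormal. Let $a$ and $b$ be self-adjoint operators on $\cH_B$ and $\cH_B\otimes\cH_{A'}$, respectively, with
\begin{equation}\label{eq:normal}
\langle V\psi,aV\psi\rangle=\langle V\psi,bV\psi\rangle=0,\qquad\langle V\phi,aV\psi\rangle=\tfrac1{\sqrt2},\qquad\langle V\phi,bV\psi\rangle=\tfrac i{\sqrt2}.
\end{equation}
Define $\sigma,\tau\geq0$ by $\sigma^2=\norm{aV\psi}^2-\frac12$ and $\tau^2=\norm{bV\psi}^2-\frac12$, and suppose that $\sigma\tau<1/2$. Let $a_n=n^{-1/2}\sum_{j=1}^na^{(j)}$, where $a^{(j)}$ acts on the $j$-th copy, and define $b_n$ likewise.

Then for some $n$ there are non-zero vectors in $\cH^{\otimes n}$ and operators $G=g(a_n)$, $F=h(b_n)$ for which, in Lemma \ref{lem:entropy} applied to $V^{\otimes n}$, the right side of \eqref{eq:bob} is smaller than the right side of \eqref{eq:eve}. In particular, $H(U|O)<H(U|E^n)$.
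\end{proposition}

\begin{proof}
Take $g,h,\xi_\pm$ from Lemma \ref{lem:model}. Let $c=(\hat x+i\hat p)/\sqrt2$, and let $e(\zeta)=e^{\zeta c^\ast}\ket0$, $\zeta\in\IC$, be the exponential vectors. They are linearly independent and span a dense subspace $\mathscr E$ of $L^2(\IR)$. Both sides of \eqref{eq:model} are continuous in $\xi_\pm$, so we may assume $\xi_\pm\in\mathscr E$. Define linear maps $\iota_n\colon\mathscr E\to\cH^{\otimes n}$ by
\begin{equation*}
\iota_ne(\zeta)=(\psi+\zeta\phi/\sqrt n)^{\otimes n}.
\end{equation*}
For $r\in\IR$ and $\zeta,\zeta'\in\IC$, Taylor expansion and \eqref{eq:normal} give
\begin{multline*}
\big\langle V(\psi+\zeta\phi/\sqrt n),e^{ira/\sqrt n}V(\psi+\zeta'\phi/\sqrt n)\big\rangle\\
=1+\frac1n\Big(\bar\zeta\zeta'+\frac{ir(\bar\zeta+\zeta')}{\sqrt2}-\frac{r^2}4-\frac{r^2\sigma^2}2\Big)+O(n^{-3/2}).
\end{multline*}
The $n$-th power converges to $e^{-r^2\sigma^2/2}\langle e(\zeta),e^{ir\hat x}e(\zeta')\rangle$. For $b$ the term $\bar\zeta+\zeta'$ is replaced by $i\bar\zeta-i\zeta'$, and the limit is $e^{-r^2\tau^2/2}\langle e(\zeta),e^{ir\hat p}e(\zeta')\rangle$. By sesquilinearity and L\'evy's continuity theorem,
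\begin{align*}
\langle V^{\otimes n}\iota_n\xi,f(a_n)V^{\otimes n}\iota_n\xi\rangle&\to\langle\xi,f_\sigma(\hat x)\xi\rangle,\\
\langle V^{\otimes n}\iota_n\xi,f(b_n)V^{\otimes n}\iota_n\xi\rangle&\to\langle\xi,f_\tau(\hat p)\xi\rangle
\end{align*}
for all $\xi\in\mathscr E$ and all bounded continuous $f$. Hence, for the vectors $\iota_n\xi_\pm$, the right sides of \eqref{eq:bob} and \eqref{eq:eve} converge to the left and the right side of \eqref{eq:model}. For large $n$ the strict inequality holds, and it forces both vectors to be non-zero.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{thm:main}]
Since $Q(\cN^{\otimes n})=nQ(\cN)$, it suffices to show that $Q(\cN)>0$ if $\Phi=\cN^\dagger$ violates \eqref{eq:S}. Choose $z$ and a unit vector $\psi$ with
\begin{equation}\label{eq:violation}
\norm{\Phi(z)\psi}^2>\tfrac12\langle\psi,\Phi(z^\ast z+zz^\ast)\psi\rangle.
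\end{equation}
Subtracting the scalar $\langle\psi,\Phi(z)\psi\rangle$ from $z$ lowers both sides by the same amount, so we may assume that this scalar is zero. Let $\mu=\norm{\Phi(z)\psi}$, $\phi=\Phi(z)\psi/\mu$ and $\nu=\langle\phi,\Phi(z^\ast)\psi\rangle$. Then $\phi\perp\psi$. Multiplying $z$ by $e^{i\theta}$ multiplies $\nu$ by $e^{-2i\theta}$, so we may also assume $\nu\geq0$.

Write $z=a_0-ib_0$ with $a_0,b_0$ self-adjoint. Both have mean zero in $V\psi$, and
\begin{equation*}
\langle V\phi,a_0V\psi\rangle=\frac{\mu+\nu}2,\qquad\langle V\phi,b_0V\psi\rangle=i\,\frac{\mu-\nu}2.
\end{equation*}
By the Cauchy--Schwarz inequality we can define $s,t\geq0$ by
\begin{equation*}
s^2=\norm{a_0V\psi}^2-\frac{(\mu+\nu)^2}4,\qquad t^2=\norm{b_0V\psi}^2-\frac{(\mu-\nu)^2}4.
\end{equation*}
Since $\frac12(z^\ast z+zz^\ast)=a_0^2+b_0^2$, inequality \eqref{eq:violation} reads $s^2+t^2<(\mu^2-\nu^2)/2$. In particular $\mu>\nu$. The operators $a=\sqrt2a_0/(\mu+\nu)$ and $b=\sqrt2b_0/(\mu-\nu)$ satisfy \eqref{eq:normal}, and
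\begin{equation*}
\sigma\tau=\frac{2st}{\mu^2-\nu^2}\leq\frac{s^2+t^2}{\mu^2-\nu^2}<\frac12.
\end{equation*}
Proposition \ref{prop:clt} with trivial $A'$ and Lemma \ref{lem:entropy} give $n$ and $\rho$ with $I_c(\rho,\cN^{\otimes n})>0$.
\end{proof}

\begin{remark}
The condition $\sigma\tau<1/2$ violates the Arthurs--Kelly bound for joint measurements \cite{AK65}, and it has the form of Reid's criterion for EPR correlations \cite{Rei89}. Lemma \ref{lem:hardy} is not constructive and gives no control of $\norm\xi$. Our proof therefore yields no explicit rate, and we expect the rates to be extremely small near the threshold.
\end{remark}

\begin{example}[Qubit channels]\label{ex:qubit}
Let $\lambda_1,\lambda_2$ be the two largest singular values of the linear part of a qubit channel in the Bloch representation. After unitary rotations, $\Phi(X)-\lambda_1X$ and $\Phi(Y)-\lambda_2Y$ are scalars. For $z=\lambda_1X-i\lambda_2Y$, both $\bra1\Phi(z)\ket0$ and $\frac12(z^\ast z+zz^\ast)$ equal $\lambda_1^2+\lambda_2^2$. Hence
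\begin{equation*}
\lambda_1^2+\lambda_2^2>1\quad\Longrightarrow\quad Q(\cN)>0.
\end{equation*}
The generalized amplitude damping channel with damping probability $\gamma$ has $\lambda_1=\lambda_2=\sqrt{1-\gamma}$ at every temperature, and it is antidegradable for $\gamma\geq1/2$ \cite{KSW20}. Thus its quantum capacity is positive if and only if $\gamma<1/2$.
\end{example}

\begin{example}[Depolarizing channel]\label{ex:depolarizing}
Let $\cN$ apply each of $X,Y,Z$ with probability $p/3$, and put $\lambda=1-4p/3$. Example \ref{ex:qubit} gives $Q(\cN)>0$ for $p<\frac34(1-2^{-1/2})\approx0.2197$. Three copies do better.

For unit vectors $\psi,\phi$ let $\rho=\cN^{\otimes3}(\ket\psi\bra\psi)$ and $T=\cN^{\otimes3}(\ket\phi\bra\psi)$. In an eigenbasis of $\rho$ with eigenvalues $\rho_i$, put
\begin{equation*}
z_{ij}=\frac{2T_{ij}}{\rho_i+\rho_j},\qquad\eta=\sum_{i,j}\frac{2\abs{T_{ij}}^2}{\rho_i+\rho_j}.
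\end{equation*}
Both $\tr(T^\ast z)$ and $\frac12\tr(\rho(z^\ast z+zz^\ast))$ equal $\eta$, so \eqref{eq:S} fails for $\cN^{\otimes3}$ if $\eta>1$.

Let $\psi$ and $\phi$ be the normalized sums of the basis vectors of Hamming weight one and two, and let $u=(1+\lambda)/2$, $v=(1-\lambda)/2$. Then $3\rho$ and $3T$ are the coefficients of $st$ and $s^2t$ in $A^{\otimes3}$, where
\begin{equation*}
A=\begin{pmatrix}u+vst&\lambda t\\\lambda s&v+ust\end{pmatrix},\qquad\det A=uv(1+st)^2.
\end{equation*}
In the total spin basis, $A^{\otimes3}$ is the direct sum of $\mathrm{Sym}^3A$ and two copies of $(\det A)A$. On the first block, $3\rho$ is diagonal with entries
\begin{equation*}
3u^2v,\quad u(u^2+2v^2+2\lambda^2),\quad v(v^2+2u^2+2\lambda^2),\quad3uv^2,
\end{equation*}
and $3T/\lambda$ is subdiagonal with entries $2\sqrt3uv$, $1+2\lambda^2$, $2\sqrt3uv$. On each of the other blocks, $3\rho$ has the diagonal entries $uv(1+u)$, $uv(1+v)$, and $3T/\lambda$ has the single subdiagonal entry $2uv$. With $r=\lambda^2$ this gives
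\begin{equation*}
\eta=2r\left(\frac{4(1+2r)^2}{9(1+3r)}+\frac{2(1-r)}9+\frac{6(1-r^2)}{9+23r+16r^2}\right).
\end{equation*}
For $r=1/2$ we get $\eta=2218/2205$, and for $p=0.2213$ we get $\eta>1.0002$. By data processing, $Q(\cN)>0$ for all $p\leq0.2213$. In particular, \eqref{eq:S} is not tensor stable. Whether the threshold equals the no-cloning bound $1/4$ remains open.
\end{example}

We close this section with an infinite-dimensional application. Let $\cG_{\kappa,\nu}$ be the phase-insensitive Gaussian channel on one mode that multiplies the mean amplitude by $\sqrt\kappa$ and maps the vacuum to the thermal state with mean photon number $\nu\geq(\kappa-1)_+$.

\begin{theorem}\label{thm:gaussian}
One has $Q(\cG_{\kappa,\nu})>0$ if and only if $\nu<\kappa-1/2$. The same holds under any positive constraint on the mean input energy.
\end{theorem}

\begin{proof}
Let $\nu<\kappa-1/2$. Restrict the input to the span of the number states $\ket0$ and $\ket1$. At the output, apply the projection $P_k$ onto at most $k$ photons and replace the state by a flag in case of failure. This defines a finite-dimensional channel $\cN_k$. For $z=P_kc^\ast P_k$, extended by zero on the flag, we have
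\begin{equation*}
\lim_{k\to\infty}\bra1\cN_k^\dagger(z)\ket0=\sqrt\kappa,\qquad\tfrac12\bra0\cN_k^\dagger(z^\ast z+zz^\ast)\ket0\leq\nu+\tfrac12.
\end{equation*}
Here the limit exists because the outputs have finite mean photon number. So $\cN_k$ violates \eqref{eq:S} for large $k$, and $Q(\cG_{\kappa,\nu})\geq Q(\cN_k)>0$. The code uses at most one photon per mode, and padding it with vacuum inputs meets any positive energy constraint.

The converse is known \cite{LKAW19}. If $\nu\geq\nu_0=(\kappa-1/2)_+$, then $\cG_{\kappa,\nu}=\cG_{1,\nu-\nu_0}\circ\cG_{1/2,0}\circ\cG_{2\kappa,2\nu_0}$. The middle factor is a balanced beam splitter, which is antidegradable.
\end{proof}

Thus the attenuator with transmissivity $\kappa$ and $N$ thermal photons in the environment has positive capacity exactly for $\kappa>(N+1/2)/(N+1)$. The amplifier with gain $\kappa$ has it exactly for $(\kappa-1)N<1/2$, and the additive noise channel exactly for $\nu<1/2$.

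\section{Channels generated by bit and phase flips}\label{sec:flips}

For $\lambda,\mu\in[0,1]$ let $\cP_{\lambda,\mu}$ be the qubit channel with
\begin{equation*}
\cP_{\lambda,\mu}(X^sZ^t)=\lambda^s\mu^tX^sZ^t,\qquad s,t\in\{0,1\},
\end{equation*}
where $0^0=1$. It applies independent phase and bit flips with probabilities $(1-\lambda)/2$ and $(1-\mu)/2$.

Each of the two flips is generated by a projection in the sense of \cite[Theorem 5.1]{WZ21}. There the damping factor enters the gradient estimate squared, because the product of two odd elements is even. The same observation produces an intertwiner. It is a noncommutative version of the classical comparison between the binary symmetric channel and the erasure channel.

\begin{theorem}\label{thm:flips}
Let $\cN=\bigoplus_k\pi_k\cP_{\lambda_k,\mu_k}$, where $(\pi_k)$ is a finite probability vector and the receiver learns $k$. Put
\begin{equation*}
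\Delta=\sum_k\pi_k(\lambda_k^2+\mu_k^2)-1.
\end{equation*}
Then $Q(\cN)>0$ if and only if $\Delta>0$. Moreover, $Q(\cN)\leq\Delta_+\log2$.
\end{theorem}

\begin{proof}
For $z=\bigoplus_k(\lambda_kX+i\mu_kZ)$ we have $\norm{\cN^\dagger(z)}=1+\Delta$ and $\frac12\cN^\dagger(z^\ast z+zz^\ast)=1+\Delta$. If $\Delta>0$, this violates \eqref{eq:S}, and $Q(\cN)>0$ by Theorem \ref{thm:main}.

For the upper bound we may assume $\lambda_k,\mu_k>0$, since increasing these parameters does not decrease $Q$ and the bound is continuous. Let $\cM$ be the following channel. It draws $k$, then draws independent bits $\epsilon,\delta$ with means $\lambda_k^2,\mu_k^2$, applies $\cP_{\epsilon,\delta}$ and reveals $(k,\epsilon,\delta)$. Let $J$ map the operator $X^sZ^t$ in the block $k$ to the operator that equals
\begin{equation*}
(\epsilon/\lambda_k)^s(\delta/\mu_k)^tX^sZ^t
\end{equation*}
in each block $(k,\epsilon,\delta)$ and vanishes for other values of $k$. This map preserves adjoints. For $s,s'\in\{0,1\}$ one has, given $k$,
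\begin{equation*}
\IE\big[(\epsilon/\lambda_k)^{s+s'}\epsilon^{s\oplus s'}\big]=\lambda_k^{s\oplus s'},
\end{equation*}
where $\oplus$ is addition modulo $2$, and likewise for $\delta$. It follows that $\cM^\dagger(J(x)^\ast J(y))=\cN^\dagger(x^\ast y)$ for all basis elements $x,y$, and that $\cM^\dagger J=\cN^\dagger$. Theorem \ref{thm:intertwining} gives $Q(\cN)\leq Q(\cM)$.

The channel $\cM$ applies the identity $\cP_{1,1}$ with some probability $\alpha$ and erases the input by $\cP_{0,0}$ with some probability $\beta$, where $\alpha-\beta=\Delta$. A fraction $\min\{\alpha,\beta\}$ of each combines to the $50\%$ erasure channel, which is antidegradable. So are $\cP_{0,0}$, $\cP_{0,1}$ and $\cP_{1,0}$. Hence $\cM$ is a post-processing of a flagged mixture of the identity, with probability $\Delta_+$, and of antidegradable channels.

The coherent information of a flagged mixture is the average over the flags. If $\mathcal A$ is antidegradable, $B_0$ is a noiseless output of dimension $d$ and $A_0$ is the reference system, then
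\begin{equation*}
2I_c(\rho,\id\otimes\mathcal A)=I(A_0;B_0B)-I(A_0;E)\leq2\log d+I(A_0;B)-I(A_0;E)\leq2\log d.
\end{equation*}
Averaging over the flags of $n$ uses gives $Q(\cM)\leq\Delta_+\log2$.
\end{proof}

\begin{example}[Independent flips]
The channel with independent flip probabilities $q_1,q_2\leq1/2$ has positive quantum capacity if and only if $(1-2q_1)^2+(1-2q_2)^2>1$. For $q_1=q_2$ the threshold is $(2-\sqrt2)/4$.
\end{example}

\begin{example}[Dephrasure channel]
This channel flips the phase with probability $p$ and then erases the qubit with probability $q$. Its quantum capacity is positive if and only if
\begin{equation*}
q<\frac{(1-2p)^2}{1+(1-2p)^2}.
\end{equation*}
Positivity in this range is due to Leditzky, Leung and Smith \cite{LLS18}. They proved antidegradability for $q\geq(1-2p)/(2-2p)$ and left the region in between undecided. Theorem \ref{thm:flips} shows that the capacity vanishes there.
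\end{example}

We finally turn to key distribution. Alice sends uniformly random states of the computational basis through a channel, Bob measures in the same basis, and Eve keeps the environment. By the standard reduction \cite{KGR05}, the asymptotic analysis of BB84 at error rate $q$ concerns all Pauli channels that multiply $X$ and $Z$ by $\lambda=1-2q$. For the six-state protocol, $Y$ is multiplied by $\lambda$ as well. We call $q\leq1/2$ \emph{tolerable} if a single classical post-processing with one-way communication yields secret key at a positive rate for all these channels.

\begin{theorem}\label{thm:bb84}
The error rate $q$ is tolerable for BB84 if and only if $q<(2-\sqrt2)/4$. It is tolerable for the six-state protocol if $\lambda^3+3\lambda^2-\lambda-1>0$, in particular for $q\leq0.1624$.
\end{theorem}

\begin{proof}
For $q\geq(2-\sqrt2)/4$ the channel $\cP_{\lambda,\lambda}$ is antidegradable, and one-way communication yields no key \cite{FGG+97,MCL06,SS08}.

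For the positive statements, let $V$ be the isometry $\ket j\mapsto\ket j_{A'}\ket j_A$ followed by the Stinespring isometry of the channel on $A$. Let $\psi=(\ket0+\ket1)/\sqrt2$ and $\phi=(\ket0-\ket1)/\sqrt2$. For BB84 put
\begin{equation*}
a=\frac{Z_B}{\sqrt2\lambda},\qquad b=-\frac{Y_{A'}X_B}{\sqrt2\lambda}.
\end{equation*}
Then $V^\ast aV=Z/\sqrt2$ and $V^\ast bV=-Y/\sqrt2$, so \eqref{eq:normal} holds. We have $\sigma^2=\tau^2=\frac12(\lambda^{-2}-1)$, and $\sigma\tau<1/2$ is equivalent to $q<(2-\sqrt2)/4$. For the six-state protocol keep $a$ and put
\begin{equation*}
b=-\frac{Y_{A'}X_B+X_{A'}Y_B}{2\sqrt2\lambda}.
\end{equation*}
Again \eqref{eq:normal} holds. Now $b^2=(1+Z_{A'}Z_B)/(4\lambda^2)$, so $\tau^2=(1+\lambda)/(4\lambda^2)-\frac12$. The condition $\sigma\tau<1/2$ becomes $\lambda^3+3\lambda^2-\lambda-1>0$.

In both cases Proposition \ref{prop:clt} gives $n$ and $\xi_\pm\in(\IC^2)^{\otimes n}$ with $H(U|O)<H(U|E^n)$. For BB84, the operators $V^\ast e^{ira}V$ and $V^\ast e^{irb}V$ depend only on $\lambda$. Hence the same vectors give the same bounds \eqref{eq:bob} and \eqref{eq:eve} for all admissible channels.

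After tracing out $A'$, the channel input is the basis state $\ket w$, $w\in\{0,1\}^n$, with probability $\abs{\braket{w|\xi_U}}^2/\norm{\xi_U}^2$. Moreover, $O$ is a function of Bob's outcomes in the computational basis. Alice can realize this ensemble after the transmission. For each block of $n$ raw bits she draws $U$ and $w$ and announces the sum modulo $2$ of $w$ and her block. Bob adds the announcement to his block and computes $O$.

The announcement is uniform and independent of $(U,w)$. Since the channel is a Pauli channel, Bob's corrected block is distributed as if $\ket w$ had been sent, and Eve's state differs from her state for the input $\ket w$ by a unitary determined by the announcement. One-way error correction and privacy amplification \cite{DW05} now give key at the rate $(H(U|E^n)-H(U|O))/n$, which is bounded below by a positive constant that does not depend on the channel.
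\end{proof}

\end{document}
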